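# Rigidity of critical circle mappings at the threshold of smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two $C^{2+\alpha}$ critical circle maps with the same odd order and the same irrational rotation number are $C^1$ conjugate. The conjugacy is $C^{1+\beta}$ for almost every rotation number, including all those of bounded type. This answers a question of Guarino, Martens and de Melo. The smoothness is optimal: for every irrational rotation number, rigidity fails in the class $C^2$. Nevertheless, the renormalizations of $C^2$ maps always converge together.

## 1. Introduction

This paper determines how much smoothness is needed for the rigidity of critical circle mappings.

A class of dynamical systems is *rigid* if topological conjugacy between its members forces smooth conjugacy. Rigidity needs some smoothness, because a rough map can carry unrelated geometry at every scale. For circle diffeomorphisms with rotation number of bounded type, Katznelson and Ornstein [KO] and Sinai and Khanin [SK] showed that $C^{2+\alpha}$ is enough. For period doubling, Davie [D] extended the renormalization picture to $C^{2+\alpha}$ unimodal maps, and the picture deteriorates at $C^2$ and below [CMMT].

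For critical circle maps the theory has required more derivatives. Yoccoz [Yo] gave the topological classification, and Herman [H] and Świątek [S] proved the real a-priori bounds. De Faria and de Melo showed in [FM1] that exponential convergence of renormalization yields a $C^{1+\beta}$ conjugacy for bounded type, and in [FM2] they proved this convergence for real-analytic maps. Yampolsky [Y] and Khmelev and Yampolsky [KY] extended the analytic theory to all rotation numbers, and Khanin and Teplinsky [KT] deduced $C^1$ rigidity. For general rotation numbers, $C^1$ cannot be improved to $C^{1+\beta}$ [FM1, A].

In finite smoothness, Guarino and de Melo [GM] treated $C^3$ maps of bounded type. Guarino, Martens and de Melo [GMM] treated $C^4$ maps with any irrational rotation number, and left the following open.

**Question** [GMM, §1]. *Does rigidity hold for $C^3$ maps with unbounded combinatorics? Does it hold for $C^{2+\alpha}$ maps, even with bounded combinatorics?*

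We show that both answers are affirmative, and that one cannot go down to $C^2$.

### 1.1 Summary of results

The first theorem covers all irrational rotation numbers. We write $q_n$ for the denominators of their convergents. The proof is completed in §4.

**First Main Theorem.** *Let $f$ and $g$ be $C^2$ critical circle maps with the same odd order and the same irrational rotation number. Let $h$ be the conjugacy that matches their critical points.*

*(a) The renormalizations of $f$ and $g$ converge together in the $C^2$ topology.*

*(b) If $f$ and $g$ are $C^{2+\alpha}$ for some $\alpha>0$, then the convergence is exponential and $h$ is a $C^1$ diffeomorphism. Moreover, $h$ is $C^{1+\beta}$ at the critical point for some $\beta>0$.*

*(c) If in addition $\log q_n=O(n)$, then $h$ is $C^{1+\beta}$ on the whole circle for some $\beta>0$.*

The condition in (c) holds for bounded type and for Lebesgue almost every rotation number. The second theorem, proved in §5, shows that the hypothesis in (b) is sharp on the Hölder scale.

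**Second Main Theorem.** *Let $f$ be a $C^\infty$ critical circle map with any irrational rotation number. Arbitrarily $C^2$-close to $f$ there is a $C^2$ critical circle map $g$ with the same rotation number, equal to $f$ near the critical point, such that the conjugacy matching the critical points is not Lipschitz.*

Thus the class $C^2$ has universality without rigidity. For bounded type, the second derivative need only be controlled in the mean. In Appendix B we prove convergence of renormalization for maps with integrable nonlinearity, and $C^{1+\beta}$ rigidity for a Sobolev class containing maps that are not $C^2$.

The plan of the proof comes from [MP, GM, GMM]: shadow the renormalizations by analytic pairs, prove that renormalization is Lipschitz on topological classes, and apply the analytic theory. In [GMM] the Lipschitz estimate requires $C^3$ bounds and negative Schwarzian derivative, and the shadowing uses asymptotically holomorphic extensions. We replace both arguments. Our Lipschitz estimate (§3.4) involves only two derivatives, even in arbitrarily long saddle-node passages. It keeps the idea of synchronization by order from [GMM]. Our shadowing (§3.2) reduces to a linear Cousin problem.

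We do not treat non-integer orders, and we do not find the exact modulus of continuity of the second derivative at which rigidity is lost.

## 2. Preliminaries

This section fixes the notation, recalls the real bounds, and sets up renormalization. It ends with the theorem on analytic maps that we shall use.

### 2.1 Critical circle mappings

Let $S^1=\mathbb R/\mathbb Z$ and fix an odd integer $p\ge3$. A *$C^r$ critical circle map of order $p$* is an orientation-preserving $C^r$ homeomorphism $f$ with $Df>0$ away from $0$, such that $f=f(0)+\psi^p$ near $0$ for a local $C^r$ diffeomorphism $\psi$ fixing $0$.

The *nonlinearity* $N\phi=D^2\phi/D\phi$ satisfies $N(\phi\circ\chi)=(N\phi\circ\chi)\,D\chi+N\chi$. The Schwarzian derivative is $S\phi=DN\phi-\frac12(N\phi)^2$. For a lift of $f$, put
$$\nu(x)=Nf(x)-\frac{p-1}{x},\qquad |x|\le 3/4 .$$
We call $\nu$ the *regular part* of $Nf$. Near $0$ it equals $(p-1)D\log(\psi/x)+N\psi$. So $\nu$ is continuous if $f$ is $C^2$, and Hölder if $f$ is $C^{2+\alpha}$. Let $\omega$ be a concave modulus of continuity for $\nu$, common to both maps when two are given.

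We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the given maps, and $A\asymp B$ if also $B\lesssim A$. Such constants never depend on the level $n$. The letter $\theta$ denotes an exponent in $(0,1)$, which may decrease finitely many times. Primes label a second object and never denote derivatives.

### 2.2 The real bounds

Let the rotation number be $[a_0,a_1,\dots]$, so that $q_0=1$, $q_1=a_0$ and $q_{n+1}=a_nq_n+q_{n-1}$. Let $I_n$ be the interval with endpoints $0$ and $f^{q_n}(0)$. Put $I_n^j=f^j(I_n)$ and $J_n=I_{n-1}\cup I_n$. The dynamical partition is
$$\mathcal P_n=\{I_{n-1}^j:0\le j<q_n\}\cup\{I_n^j:0\le j<q_{n-1}\}.$$
We use the following facts [FM1, §3 and Lemma A.5].

**(R1)** Adjacent atoms of $\mathcal P_n$ are comparable, and $|I_{n-1}^{q_n}|\asymp|I_{n-1}|$. For some $\mu<1$, an atom of $\mathcal P_{n+m}$ has relative length $\lesssim\mu^m$ in the atom of $\mathcal P_n$ containing it.

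**(R2)** There is a neighborhood of $I_{n-1}^1$, with definite space on both sides, on which the maps $f^j$, $j<q_n$, are diffeomorphisms with bounded distortion. Its images have bounded overlap.

**(R3)** If $\ell_j=|I_{n-1}^j|$ and $D_j=\operatorname{dist}(I_{n-1}^j,0)$, then $\sum_{0<j<q_n}(\ell_j/D_j)^2\lesssim1$.

Their proofs use only the power law, the cross-ratio inequality and the Koebe principle, which hold for $C^2$ maps [MS, Ch. IV]. Indeed, on an interval $T$ not containing $0$, the map $f$ is $x^p$ followed by a diffeomorphism whose log-derivative has variation $\int_T|\nu|$. So $f$ contracts cross-ratios in $T$ by at most a factor $\exp(-C\int_T|\nu|)$.

All errors will be measured by the decreasing sequence
$$e_n=\omega(\mu^n)+\mu^n .$$
It tends to zero, and does so exponentially for $C^{2+\alpha}$ maps.

### 2.3 Pairs and their renormalization

A *pair* $\zeta=(F,G)$ consists of increasing homeomorphisms
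$$F:[0,1]\to[-\lambda,\gamma],\qquad G:[-\lambda,0]\to[\gamma,1],\qquad \lambda>0,\quad 0<\gamma<1 .$$
Put $\hat G(x)=G(-\lambda x)$ for $x\in[0,1]$. We require that $F$ and $\hat G$ be $C^2$, with nonlinearities of the form $(p-1)/x$ plus a continuous function. The distance between two pairs is
$$d(\zeta,\zeta')=|\lambda-\lambda'|+|\gamma-\gamma'|+\|NF-NF'\|_\infty+\|N\hat G-N\hat G'\|_\infty .$$
A map is recovered from its nonlinearity and its endpoint values by two integrations. So, on pairs with bounded geometry and bounded regular parts, $d$ controls the $C^2$ distance between the branches and the difference between the logarithms of their derivatives.

Let $T$ equal $F$ on $[0,1]$ and $G$ on $[-\lambda,0)$. It induces a circle homeomorphism. The *rotation number* $\rho(\zeta)$ is the asymptotic ratio of $G$-steps to $F$-steps along an orbit. If $y$ is reached from $0$ by $k$ steps of $F$ and $l$ steps of $G$, then
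$$y\ge0\ \Rightarrow\ l\ge k\rho(\zeta),\qquad y\le0\ \Rightarrow\ l\le k\rho(\zeta).\tag{1}$$

Suppose $\rho(\zeta)$ is irrational. Put $x_i=F^i(1)$ and $\Delta_i=[x_{i+1},x_i]$, and let $a$ be the *height*, defined by $x_{a+1}<0<x_a$. The *renormalization* $\mathcal R\zeta=(F_1,G_1)$ is given by
$$F_1=-\lambda^{-1}F^a\circ\hat G,\qquad \hat G_1(x)=-\lambda^{-1}F(x_ax),\qquad \lambda_1=x_a/\lambda,\qquad \gamma_1=-x_{a+1}/\lambda .\tag{2}$$

The pair $\mathcal R^nf$ is $(f^{q_n},f^{q_{n-1}})$, in the linear coordinate in which $I_{n-1}=[0,1]$. Its height is $a_n$. By the real bounds,
$$\lambda\asymp\gamma\asymp1-\gamma\asymp x_a\asymp|x_{a+1}|\asymp1,$$
its branches are uniformly Lipschitz, and the orbit of $0$ is dense.

**Lemma 2.1** (Order). *There is $K_0$ with the following property. Let $\zeta=\mathcal R^nf$, let $\delta>0$ be small, and let $\zeta'$ be a pair with $|G'-G|\le\delta$ on the common domain. If $F'\ge F+K_0\delta$, then $\rho(\zeta')<\rho(\zeta)$. If $F'\le F-K_0\delta$, then $\rho(\zeta')>\rho(\zeta)$.*

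*Proof.* Let $y_j$ and $y_j'$ be the two orbits of $0$. In the first case, put $\chi(x)=x$ for $x\le0$ and $\chi(x)=(1-\delta/\gamma)x$ for $x\ge0$. We claim that $y_j'\ge\chi(y_j)$ as long as the orbits have used the same branches.

For a $G$-step we have $y_j\le y_j'<0$, so $y'_{j+1}\ge y_{j+1}-\delta\ge\chi(y_{j+1})$. For an $F$-step and large $K_0$, the Lipschitz bound on $F$ gives
$$y'_{j+1}\ge F(y_j')+K_0\delta\ge y_{j+1}+K_0\delta/2 .$$
This proves the claim.

The orbit $y_j$ comes arbitrarily close to $0$ from the left, and such points are produced by $F$-steps. Hence the orbits eventually separate, and at that moment $y_j<0\le y_j'$. By (1), $\rho(\zeta')\le l/k<\rho(\zeta)$.

In the second case, take $\chi(x)=(1+\delta/\gamma)x$ for $x\ge0$, reverse the inequalities, and use points close to $0$ on the right. ∎

### 2.4 The analytic theorem

An *analytic commuting pair* is a pair whose branches are real-analytic on neighborhoods of their domains and commute near $0$. The following theorem is due to de Faria and de Melo [FM2] and Khmelev and Yampolsky [KY]. The uniform version we need is stated in [GMM, §2].

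**Theorem 2.2.** *Let $\mathcal K$ be a $C^\omega$-compact set of analytic commuting pairs of order $p$. There are $C>0$ and $\sigma<1$ such that, whenever $\zeta,\zeta'\in\mathcal K$ have the same irrational rotation number, the $C^0$ distance between $\mathcal R^m\zeta$ and $\mathcal R^m\zeta'$ is at most $C\sigma^m$.*

On uniformly Lipschitz pairs with $\lambda\asymp1$, this $C^0$ distance is comparable to $|\lambda-\lambda'|+\|F-F'\|_\infty+\|\hat G-\hat G'\|_\infty$.

We also use the *two-constants theorem*. If a holomorphic function is bounded on a definite neighborhood of a real interval and is $O(\varepsilon)$ on that interval, then it is $O(\varepsilon^\theta)$, together with its derivatives, on a smaller definite neighborhood.

## 3. Convergence of renormalization

Throughout this section $f$ is $C^2$, the level $n$ is large, and $\mathcal R^nf=(F,G)$. We extend $F$ and $G$ slightly beyond their domains as the same iterates of $f$. They then commute near $0$.

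### 3.1 Analytic approximation of the branches

**Proposition 3.1.** *There are real-symmetric univalent maps $\Phi$ and $\Psi$, defined on complex neighborhoods of definite size of $[0,1]$ and $[-\lambda^p,0]$, with the following properties.*

*(a) We have $\Phi(0)=-\lambda$, $\Psi(0)=1$ and $|D\Phi|\asymp|D\Psi|\asymp1$. On the real line, $S\Phi\le0$ and $S\Psi\le0$.*

*(b) The map $\tilde F(x)=\Phi(x^p)$ satisfies $|F-\tilde F|+|NF-N\tilde F|\lesssim e_n$ on a definite real neighborhood of $[0,1]$. The same holds for $G$ and $\tilde G(x)=\Psi(x^p)$ near $[-\lambda,0]$.*

*Moreover, the maps $f^{q_n-j}:I_{n-1}^j\to I_{n-1}^{q_n}$, $1\le j\le q_n$, have bounded nonlinearity after affine rescaling.*

The proof is in Appendix A. It follows that the regular part $\nu_F$ of $NF$ is bounded and almost Lipschitz:
$$|\nu_F(x)-\nu_F(y)|+|D^2F(x)-D^2F(y)|\lesssim|x-y|+e_n .\tag{3}$$

### 3.2 Restoring commutation

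The maps $\tilde F$ and $\tilde G$ need not commute. We correct $\Phi$ so that they do. Working in the variable $x^p$ keeps the critical point intact.

**Proposition 3.2.** *There are analytic commuting pairs $\zeta_n$, all in one $C^\omega$-compact set, such that $\rho(\zeta_n)=\rho(\mathcal R^nf)$ and $d(\zeta_n,\mathcal R^nf)\lesssim e_n^\theta$.*

*Proof.* Put $U=\Psi^p$. This map sends a neighborhood of $0$ conformally onto a neighborhood of $1$. Commutation of $\tilde F$ and $\tilde G$ is equivalent to
$$\Phi\circ U=\tilde G\circ\Phi\quad\text{near }0.\tag{4}$$
Since $F$ and $G$ commute, (4) holds up to $O(e_n)$ on a definite real interval.

Glue the two ends of a thin symmetric neighborhood of $[0,1]$ by $U$. The result is a symmetric annulus with modulus bounded below. Uniformizing it gives a real-symmetric univalent map $H_1$ near $[0,1]$, with $H_1(0)=0$ and $H_1\circ U=H_1+1$ near $0$.

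Likewise, $\tilde G$ is univalent near $-\lambda$. So there is $H_2$ near $[-\lambda,\tilde G(-\lambda)]$ with $H_2\circ\tilde G=H_2+1$ near $-\lambda$. By Koebe's theorem, $H_1^{\pm1}$ and $H_2^{\pm1}$ are bounded on definite neighborhoods.

Let $K=H_2\circ\Phi\circ H_1^{-1}$ and $m(u)=K(u+1)-K(u)-1$. By the two-constants theorem, $|m|\lesssim e_n^\theta$ on a definite disc $|u|<2s$. Define
$$k(u)=\frac1{2i}\int_{-is}^{is}m(\xi)\cot\pi(\xi-u)\,d\xi,\qquad 0<\operatorname{Re}u<1 .$$
Moving the contour extends $k$ to a definite neighborhood of $[0,1]$. There $k$ is real-symmetric and $|k|\lesssim e_n^\theta$. The residue theorem gives $k(u+1)-k(u)=m(u)$ near $0$.

Consequently, for small real $t$, the map
$$\Phi_t=H_2^{-1}\circ(K-k+t)\circ H_1$$
satisfies (4) exactly. Thus $F_t(x)=\Phi_t(x^p)$ and $\tilde G$ form an analytic commuting pair. Its distance to $\mathcal R^nf$ is $\lesssim e_n^\theta+|t|$.

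We have $\partial_tF_t\asymp1$. By Lemma 2.1, the rotation numbers at $t=\pm Ce_n^\theta$ lie on opposite sides of $\rho(\mathcal R^nf)$ when $C$ is large. By continuity, some intermediate $t$ gives the right rotation number. All these pairs have uniform bounds on definite complex neighborhoods, so they lie in a compact set. ∎

### 3.3 Passing through a saddle-node

Let $v(x)=x-F(x)>0$, and let $\varepsilon=v(z)$ be its minimum on $[0,1]$.

**Lemma 3.3.** *There is a constant $\varepsilon_0>0$ such that, if $\varepsilon<\varepsilon_0$, then $D^2v\asymp1$ on a definite neighborhood of $z$, and $v\asymp1$ outside it. In particular $v(x)\asymp\varepsilon+(x-z)^2$.*

*Proof.* Consider any sequence of levels along which $\varepsilon\to0$. By Proposition 3.1, a subsequence of the maps $F$ converges in $C^2$ to an analytic map $F_\infty$ with $SF_\infty<0$ on $(0,1]$. The function $x-F_\infty(x)$ is nonnegative, and positive at both endpoints.

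At a zero of this function, $DF_\infty=1$. If $D^2F_\infty$ also vanished there, then $D^3F_\infty<0$ and the function would change sign. So every zero is nondegenerate. Between two zeros $DF_\infty$ would have a positive local minimum, which negative Schwarzian derivative excludes. The lemma follows by compactness. ∎

Since $NF$ is bounded on $[x_a,1]$ and the $\Delta_i$ are disjoint, the maps $F^i|\Delta_0$, $i\le a$, have bounded distortion. For $i<a$ we also have $v\asymp|\Delta_i|$ on $\Delta_i$, so each such interval contributes $\asymp1$ to $\int dx/v$. Integrating gives the estimate of Yoccoz's lemma:
$$|\Delta_i|\asymp m_i^{-2},\qquad m_i=\min(i+1,\,a+1-i),\qquad a\asymp\varepsilon^{-1/2}.\tag{5}$$
When $\varepsilon\ge\varepsilon_0$, the height is bounded and (5) is trivial.

The next lemma compares two passages that end at nearly the same point. Let $\iota:[0,1]\to\Delta_0$ be affine with $\iota(0)=1$, and put $\phi_i=F^i\circ\iota$.

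**Lemma 3.4.** *Let $\delta\ge e_n$ be small. Let $F_*$ be an increasing map with $\|F_*-F\|_{C^2}\le\delta$, and mark its objects by a star. Suppose that $x_a^*$ is defined and $|x_a^*-x_a|\le\delta$. Then, for $0\le i\le a$,*
$$|\phi_i-\phi_i^*|+|\log(D\phi_i/D\phi_i^*)|+|N\phi_i-N\phi_i^*|\lesssim\delta\quad\text{on }[0,1].$$

*Proof.* We first show that
$$|x_i-x_i^*|+\bigl|\log(|\Delta_i|/|\Delta_i^*|)\bigr|\lesssim\delta .\tag{6}$$
This is clear if $a$ is bounded, so assume $\varepsilon<\varepsilon_0$.

By Lemma 3.3, the displacement of $F_*$ has a nondegenerate minimum at a point $z_*=z+O(\delta)$. Conjugate $F_*$ by the affine map that fixes $1$ and takes $z$ to $z_*$. By (3), this changes $F_*$ by $O(\delta)$ in $C^2[x_a/2,1]$, and it does not affect the truth of (6). So we may assume $z_*=z$. Then
$$v_*(x)-v(x)=\eta+O\bigl(\delta(x-z)^2\bigr),\qquad \eta=\varepsilon_*-\varepsilon .\tag{7}$$
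Both orbits cross the channel in $a$ steps. So (5) holds for both maps, whence $\varepsilon_*\asymp\varepsilon$ and $v_*\asymp v$.

Define a Fatou coordinate on $[x_{a+1},1]$ by $\tau(\phi_i(u))=i+u$. It satisfies $\tau\circ F=\tau+1$ on $[x_a,1]$. By bounded distortion, $-D\tau\asymp|\Delta_i|^{-1}$ on $\Delta_i$. For $i<a$ we therefore have
$$\tau(x_{i+1}^*)-\tau(x_i^*)-1=\tau(F_*x_i^*)-\tau(Fx_i^*)=W_i\,(v_*-v)(x_i^*),\tag{8}$$
where $W_i\asymp1/v(x_i^*)\asymp m_i^2$.

Sum (8) over $i<a$. The left side adds up to $\tau(x_a^*)-\tau(x_a)=O(\delta)$. By (7), the right side adds up to $\eta\sum W_i+O(\delta a)$. Since $\sum W_i\asymp a^3$, we get
$$|\eta|\lesssim\delta a^{-2}\asymp\delta\varepsilon .$$
Hence $v_*/v=1+O(\delta)$, and each term in (8) is $O(\delta)$.

Summing (8) from the nearer end now gives $|\tau(x_i^*)-i|\lesssim\delta m_i$, that is, $|x_i^*-x_i|\lesssim\delta/m_i$. Between these two points $|Dv|\lesssim\sqrt v\asymp1/m_i$. So
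$$|v(x_i^*)-v(x_i)|\lesssim\delta/m_i^2\asymp\delta\,v(x_i).$$
As $|\Delta_i|=v(x_i)$ and $|\Delta_i^*|=v_*(x_i^*)$, this proves (6).

Return to the original $F_*$, and put $E_i=\|N\phi_i-N\phi_i^*\|_\infty$. By (6),
$$|\phi_i-\phi_i^*|+|\log(D\phi_i/D\phi_i^*)|\lesssim\delta+E_i$$
as long as $E_i\le1$. The chain rule reads $N\phi_{i+1}=N\phi_i+(NF\circ\phi_i)\,D\phi_i$. Together with (3), it gives
$$E_{i+1}\le E_i+C|\Delta_i|\,(\delta+E_i).\tag{9}$$
Since $E_0=0$ and $\sum|\Delta_i|\lesssim1$, we conclude that $E_i\lesssim\delta$. ∎

### 3.4 The Lipschitz estimate

**Proposition 3.5.** *There are $L>1$ and $\delta_0>0$ with the following property. Let $\zeta=\mathcal R^nf$, and let $\zeta'$ be any pair with the same rotation number. If $d(\zeta,\zeta')\le\delta$ and $e_n\le\delta\le\delta_0$, then the conclusion of Lemma 3.4 holds for $F_*=F'$, and*
$$d(\mathcal R\zeta,\mathcal R\zeta')\le L\delta .$$

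*Proof.* The two pairs have the same height $a$. We claim that $|x_a'-x_a|\lesssim\delta$.

Let $x_a(t)=(F'+t)^a(1)$. This is continuous and increasing in $t$ wherever it is defined. Since $F'-C\delta\le F\le F'+C\delta$, there is $t_0=O(\delta)$ with $x_a(t_0)=x_a$. Lemma 3.4, applied to $F'+t_0$, gives
$$(F'+t_0)^a\circ\hat G'=F^a\circ\hat G+O(\delta).\tag{10}$$

Suppose that $x_a'>x_a+M\delta$, where $M$ is a large constant and $M\delta_0$ is small. Choose $t_1\in(t_0,0)$ with $x_a(t_1)=x_a+M\delta$. For $t\in[t_0,t_1]$, the first $a$ iterates of $F'+t$ have bounded distortion on $\Delta_0'$, with a bound independent of $M$. Hence
$$\partial_t(F'+t)^a(x)=\sum_{i=1}^aD(F'+t)^{a-i}\bigl((F'+t)^i(x)\bigr)$$
has comparable values at all $x\in\Delta_0'$.

Integrating in $t$ gives $(F'+t_1)^a-(F'+t_0)^a\gtrsim M\delta$ on $\Delta_0'$. By monotonicity and (10),
$$F'^a\circ\hat G'\ge F^a\circ\hat G+(cM-C)\delta$$
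for constants $c,C>0$. So, by (2), the $F$-branches of $\mathcal R\zeta$ and $\mathcal R\zeta'$ differ everywhere by at least a constant times $M\delta$, with a fixed sign. Their $G$-branches differ by $O(\delta)$ on the common domain. For large $M$ this contradicts Lemma 2.1. The case $x_a'<x_a-M\delta$ is the same with the inequalities reversed, and the claim follows.

Lemma 3.4 now applies to $F'$. By (2), the numbers $\lambda_1$ and $\gamma_1$ change by $O(\delta)$. The regular part of $N\hat G_1$ is $x_a\nu_F(x_ax)$, and by (3) it also changes by $O(\delta)$. Finally, run the recursion (9) starting from $\hat G$ and $\hat G'$ in place of the affine parametrizations. Then $E_0\le\delta$, so $\|NF_1-NF_1'\|_\infty=E_a\lesssim\delta$. ∎

### 3.5 The rate of convergence

**Theorem 3.6.** *Let $f$ and $g$ be $C^2$ critical circle maps with the same odd order and the same irrational rotation number. Then*
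$$d(\mathcal R^nf,\mathcal R^ng)\lesssim e_{\lfloor n/2\rfloor}^{\,\theta}.$$

*Proof.* Put $e=e_{\lfloor n/2\rfloor}$, $m=\lfloor c\log(1/e)\rfloor$ and $k=n-m$. Since $e\ge\mu^{n/2}$, we can fix $c>0$ so small that $k\ge n/2$ and $L^m\le e^{-\theta/2}$.

Let $\zeta_k$ and $\zeta_k'$ be the analytic pairs given by Proposition 3.2 for $f$ and $g$. Applying Proposition 3.5 $m$ times gives
$$d(\mathcal R^nf,\mathcal R^m\zeta_k)+d(\mathcal R^ng,\mathcal R^m\zeta_k')\lesssim L^me^\theta\le e^{\theta/2}.$$
By Theorem 2.2, the $C^0$ distance between $\mathcal R^nf$ and $\mathcal R^ng$ is then $\lesssim e^{\theta/2}+\sigma^m$, which is at most a constant times a positive power of $e$.

The same bound holds on the real line for the differences $\Phi-\Phi'$ and $\Psi-\Psi'$ of the maps in Proposition 3.1. By the two-constants theorem, these differences are bounded in $C^2$ by a smaller power of $e$. Proposition 3.1(b) completes the proof. ∎

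This proves part (a) of the First Main Theorem, and the exponential convergence in part (b).

## 4. The derivative of the conjugacy

We construct $\log Dh$ as a uniform limit. Primes now refer to $g$. Put
$$\delta_n=\sup_{k\ge n}\bigl(d(\mathcal R^kf,\mathcal R^kg)+e_k\bigr).$$
For $C^{2+\alpha}$ maps this decays exponentially, by Theorem 3.6.

### 4.1 First entry maps

It is convenient to use the partition $\mathcal Q_n=f(\mathcal P_n)$, which also satisfies (R1). The interval $J_n$ is the union of two of its atoms, namely $[-\lambda,\gamma]$ and $[\gamma,1]$ in the coordinate of level $n$. The first entry map to $J_n$ sends the interior of every other atom diffeomorphically onto the interior of one of these two. By Proposition 3.1, it does so with bounded rescaled nonlinearity.

A point of $J_n\setminus J_{n+1}$ lies in some $\Delta_i$ with $i<a$, and first enters $J_{n+1}$ under $F^{a-i}$. Let $\psi_i=\phi_i\circ\phi_a^{-1}:\Delta_a\to\Delta_i$ be the inverse branch. By Proposition 3.5, for $y\in\Delta_a$ and $y'\in\Delta_a'$,
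$$|\psi_i(y)-\psi_i'(y')|+|\log D\psi_i(y)-\log D\psi_i'(y')|\lesssim\delta_n+|y-y'| .\tag{11}$$

Let $h_n:[-\lambda,1]\to[-\lambda',1]$ be the conjugacy in the coordinates of level $n$, and put $b_n=\sup|h_n-\mathrm{id}|$.

**Lemma 4.1.** *We have $b_n\lesssim\delta_n^\theta$.*

*Proof.* The three vertices of $\mathcal Q_{n+m}$ in $J_{n+m}$ are moved by $O(\delta_n)$ under $h_{n+m}$. Every vertex of $\mathcal Q_{n+m}$ in $J_n$ is obtained from one of them by applying at most one inverse branch $\psi_i$ at each level. By (11), it is moved by at most $C^{m+1}\delta_n$ under $h_n$.

The atoms have relative length $\lesssim\mu^m$, so $b_n\lesssim C^m\delta_n+\mu^m$. Take $m$ to be a small multiple of $\log(1/\delta_n)$. ∎

### 4.2 Proof of the First Main Theorem

Let $f$ and $g$ be $C^{2+\alpha}$. For $x\in S^1$, let $k\ge0$ be the first entry time of $x$ into $J_n$, and put
$$w_n(x)=\log\frac{|I_{n-1}'|}{|I_{n-1}|}+\log Df^k(x)-\log Dg^k(h(x)).$$

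*Convergence.* The difference $w_{n+1}-w_n$ equals $\log(\lambda'/\lambda)$, plus possibly a term $\log D\psi_i'(h_n(y))-\log D\psi_i(y)$ with $y\in\Delta_a$. Here $|h_n(y)-y|\lesssim b_{n+1}+\delta_n$. By (11) and Lemma 4.1,
$$|w_{n+1}-w_n|\lesssim\delta_n^\theta .$$
So $w_n$ converges uniformly and exponentially fast to a function $w$.

*Continuity.* The function $w_n$ is continuous except at vertices of $\mathcal Q_n$. At a vertex, the entry times on the two sides differ by a piece of the orbit of an endpoint of $J_n$. The derivative along this piece is $DG(-\lambda)$ or $DF(1)/DG(-\lambda)$. The logarithms of these numbers for $f$ and for $g$ differ by $O(\delta_n)$. Thus the jumps of $w_n$ are $O(\delta_n)$, and $w$ is continuous.

*Identification of $Dh$.* Let $\Delta\in\mathcal Q_n$ have entry time $k$, and put $E=f^k(\Delta)$. Let $\Gamma=g^{-k}:h(E)\to h(\Delta)$, and let $B:E\to h(E)$ be the increasing affine map. Uniformly in $\Delta$,
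$$DB=(1+o(1))\frac{|I_{n-1}'|}{|I_{n-1}|},\qquad \sup_E|B-h|=o(|h(E)|).$$
Since $\Gamma$ has bounded rescaled nonlinearity, $D\Gamma\circ B=(1+o(1))\,D\Gamma\circ h$. Therefore
$$|h(\Delta)|=\int_E(D\Gamma\circ B)\,DB=(1+o(1))\int_\Delta e^{w_n}.$$
Summing over atoms and letting $n\to\infty$, we get $|h(I)|=\int_Ie^w$ for every interval $I$. So $h$ is a $C^1$ diffeomorphism with $Dh=e^w$.

*Hölder estimates.* The function $w_n$ is constant on $J_n$, and $J_n$ contains a neighborhood of $0$ of radius at least $c^n$ for some $c>0$. Since $w-w_n$ is exponentially small, $w$ is Hölder at $0$. This proves (b).

By bounded nonlinearity, $w_n$ oscillates by $O(\mu^n)$ on the interior of each atom of $\mathcal Q_{2n}$. So the oscillation of $w$ on the atoms of $\mathcal Q_n$ is exponentially small in $n$. By (5) and (R2), an atom of $\mathcal Q_{n+1}$ has relative length $\gtrsim a_n^{-2}$ in its parent. Hence all atoms of $\mathcal Q_n$ have length $\gtrsim c^nq_n^{-2}$.

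If $\log q_n=O(n)$, this lower bound is exponential in $n$. Two points closer than that lie in the same atom or in adjacent atoms, so $w$ is Hölder. This proves (c). ∎

**Remark.** For $C^1$ rigidity we used only $\sum\delta_n^\theta<\infty$. It is therefore enough that $\omega(t)$ tend to zero faster than every power of $1/|\log t|$.

## 5. Counterexamples in the class $C^2$

We conjugate $f$ repeatedly by diffeomorphisms supported on the dynamical towers, as in the method of Anosov and Katok [AK]. The surgery of [FM1, §5] is a related construction.

The gain comes from orthogonality. A sequence of $m$ moves of size $\eta$ changes the log-derivative of the conjugacy by about $m\eta$, but it changes the nonlinearity of the map by only about $\sqrt m\,\eta$ in $L^2$. A stopping rule turns this into a uniform bound, in the spirit of [LKK].

### 5.1 An elementary move

Let $f$ be $C^\infty$, and let $f_0$ be smoothly conjugate to $f$ by a diffeomorphism fixing $0$. For large $n$, consider the intervals $E_j=I_{n-1}^j$ of $f_0$, for $1\le j\le q=q_n$. They have two properties:

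- $\sum_{j<q}|E_j|\ge c>0$, by (R1).
- The rescaled maps $f_0^{j-1}:E_1\to E_j$ are bounded in $C^3$, with derivatives bounded below [FM1, Theorem A.4 and the remark after its proof].

A smooth conjugacy is asymptotically affine on small atoms. So these constants depend only on $f$, once $n$ is large enough in terms of $f_0$. Put $r=c/16$.

Fix a smooth vector field compactly supported in $(0,1)$ that has a zero with derivative $1$. Transplant it affinely to $E_1$, and let $X_j$ be its push-forward to $E_j$. Given numbers $t_1,\dots,t_q$ with $t_1=t_q=0$, let $H$ be the time-$t_j$ map of $X_j$ on $E_j$ for $j<q$, and the identity elsewhere. Then
$$Hf_0H^{-1}=f_0\circ\xi,$$
where $\xi$ is the time-$(t_{j+1}-t_j)$ map of $X_j$ on $E_j$ for $j<q$, and the identity elsewhere.

Suppose that $|t_{j+1}-t_j|\le\eta|E_j|$ for all $j$, with $t_{j+1}=t_j$ whenever $E_j$ meets $[-r,r]$. Since $|D^2X_j|\lesssim1/|E_j|$, we have $|N\xi|\lesssim\eta$. Also $\xi\to\mathrm{id}$ in $C^1$ as $n\to\infty$. So for large $n$ the function $Y=N(Hf_0H^{-1})-Nf_0$ satisfies
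$$|Y|\le C_1\eta,\qquad \int_{E_j}Y=0,\tag{12}$$
with $C_1$ depending only on $f$. The integral vanishes because $\xi$ is the identity near the endpoints of $E_j$. Moreover, $Y$ is supported on those $E_j$ for which $t_{j+1}\ne t_j$.

Finally, $H$ is uniformly close to the identity, and it has a fixed point in $E_j$ with derivative $e^{t_j}$.

### 5.2 The counterexamples

**Lemma 5.1.** *Given $f_0$ as above and $\varepsilon,M>0$, there is a smooth diffeomorphism $H$ fixing $0$, arbitrarily close to the identity in $C^0$, such that $\max DH\ge M$, the map $Hf_0H^{-1}$ equals $f_0$ on $[-r,r]$, and*
$$|N(Hf_0H^{-1})-Nf_0|\le\varepsilon .$$

*Proof.* Let $m$ be large. Put $\eta=c_1\varepsilon/\sqrt m$, where $32C_1^2c_1^2=c/8$, and put $s=c\eta/8$. We make $m$ successive moves. Let $H_i$ be the composition of the first $i$ moves, and write $f_i=H_if_0H_i^{-1}$ and $u_i=Nf_i-Nf_0$. We arrange that
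$$\|u_i\|_\infty\le\varepsilon,\qquad \int u_i^2\le2iC_1^2\eta^2,\qquad DH_i\ge e^{is/2}\ \text{on some interval }V_i .\tag{13}$$
This holds for $i=0$. Assume it holds for some $i<m$, and take a very deep tower for $f_i$.

Call $E_j$ *free* if it misses $[-r,r]$ and $|u_i|\le\varepsilon/2$ on it. By Chebyshev's inequality, the set where $|u_i|>\varepsilon/4$ has measure at most $c/8$. Since $u_i$ is uniformly continuous and the atoms are small, the free atoms have total length at least $c/2$.

By minimality, the orbit of $0$ visits the middle third of $H_i(V_i)$ with bounded gaps, and this bound does not depend on the depth. So there is an index $j_*$ with $E_{j_*}\subset H_i(V_i)$, such that the free atoms before $j_*$ and those after $j_*$ each have total length at least $c/8$.

Let $t_j$ rise from $0$ to $s$ across the free atoms before $j_*$, and return to $0$ across those after $j_*$. The increments can be taken to be at most $\eta|E_j|$, and zero on atoms that are not free. Perform the corresponding move.

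On free atoms, $|u_{i+1}|\le\varepsilon/2+C_1\eta\le\varepsilon$ if $m$ is large. Elsewhere $u_{i+1}=u_i$. By (12), $\int u_iY\to0$ as the depth increases, which gives the second inequality in (13). The third follows from the fixed point in $E_{j_*}$ with derivative $e^s$.

After $m$ moves, $\max DH_m\ge\exp(cc_1\varepsilon\sqrt m/16)$. This exceeds $M$ for large $m$. ∎

*Proof of the Second Main Theorem.* Apply Lemma 5.1 repeatedly, starting from $f$, with errors $2^{-k}\varepsilon$. At stage $k$, choose $M$ so large that the accumulated conjugacy $h^{(k)}$ expands some interval by a factor $k+1$. Choose all later conjugacies so close to the identity that this interval remains expanded by at least $k$, and that $h^{(k)}$ converges uniformly to a map $h$.

The maps $h^{(k)}f(h^{(k)})^{-1}$ all equal $f$ on $[-r,r]$, and their nonlinearities converge uniformly. Hence they converge in $C^2$ to a critical circle map $g$, which is $O(\varepsilon)$-close to $f$.

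The limit $h$ is monotone of degree one, and satisfies $h(0)=0$ and $h\circ f=g\circ h$. If it collapsed an interval, it would collapse all iterates of that interval, and these cover the circle. So $h$ is a homeomorphism. By construction it is not Lipschitz. ∎

## Appendix A. Proof of Proposition 3.1

As in [FM1, Appendix A], we replace each factor of the return map by an analytic one. Here the replacement freezes the regular part of the nonlinearity. It suffices to treat $F$, since $G$ is a rescaled restriction of the $F$-branch of level $n-1$.

Put $q=q_n$. For $0\le j\le q$, let $A_j$ be the affine map from $[0,1]$ onto $I_{n-1}^j$ with $A_j(0)=f^j(0)$, lifted so that $|A_j(0)|\le1/2$. Put
$$\varphi_j=A_{j+1}^{-1}\circ f\circ A_j,\qquad \Phi_j=\varphi_{j-1}\circ\dots\circ\varphi_1 .$$
Then $F=B\circ\Phi_q\circ\varphi_0$, where $B=A_0^{-1}A_q$ is affine with slope $\asymp1$.

By (R2), there are fixed intervals $[0,1]\Subset W_3\Subset W_2\Subset W_1\Subset W$ with the following properties. We have $D\Phi_j\asymp1$ on $W$. For $0<j<q$, the interval $T_j=A_j\Phi_j(W)$ lies at distance $\asymp D_j\gtrsim\ell_j$ from $0$.

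Let $c_j$ be the mean of $\nu$ over $T_j$. Define $\tilde\varphi_j$ by $\tilde\varphi_j(0)=0$, $\tilde\varphi_j(1)=1$ and
$$N\tilde\varphi_j(u)=DA_j\cdot\left(\frac{p-1}{A_j(u)}+c_j\right).$$
Then
$$S\tilde\varphi_j=-\frac{(p-1)\ell_j^2}{A_j^2}-\frac12(N\tilde\varphi_j)^2<0 .$$
The map $\tilde\varphi_j$ is holomorphic on a definite neighborhood of $\Phi_j(W)$, and there $|S\tilde\varphi_j|\lesssim s_j=(\ell_j/D_j)^2$. By (R3), $\sum s_j\lesssim1$. On $\Phi_j(W)$ we have
$$\|\varphi_j-\tilde\varphi_j\|_{C^2}\lesssim\varepsilon_j=\ell_j\,\omega(\ell_j),\qquad \sum_j\varepsilon_j\lesssim e_n .\tag{14}$$
Write $\tilde\Phi_j$ for the corresponding compositions.

*Step 1: the orbits stay close.* For $u\in W_1$, put $z_j=\varphi_{q-1}\circ\dots\circ\varphi_j(\tilde\Phi_j(u))$. As long as $\tilde\Phi_j(u)\in\Phi_j(W)$, we have $|z_{j+1}-z_j|\lesssim\varepsilon_j$. By induction, $|\tilde\Phi_j-\Phi_j|\lesssim e_n$ on $W_1$ for all $j$.

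*Step 2: bounds for the analytic compositions.* Put $\Theta_{jk}=\tilde\varphi_{k-1}\circ\dots\circ\tilde\varphi_{j+1}$. This map has negative Schwarzian derivative. By Step 1 and the Koebe principle, it has derivative $\asymp1$ and bounded nonlinearity on $\tilde\Phi_{j+1}(W_2)$. By the chain rule, its Schwarzian derivative there is $O(\sum s_j)$. So the maps $\Theta_{jk}$ are bounded in $C^3$.

*Step 3: closeness in $C^2$.* On $W_3$ we have
$$\Phi_k-\tilde\Phi_k=\sum_{j=1}^{k-1}\bigl(\Theta_{jk}\circ\varphi_j-\Theta_{jk}\circ\tilde\varphi_j\bigr)\circ\Phi_j .$$
Assume inductively that $\|\Phi_j-\tilde\Phi_j\|_{C^2}\le1$ for $j<k$. By Step 2 and (14), the $j$-th term has $C^2$ norm $O(\varepsilon_j)$. Hence $\|\Phi_k-\tilde\Phi_k\|_{C^2}\lesssim e_n$, which closes the induction for large $n$. In particular the maps $\Phi_q\circ\Phi_j^{-1}$ have bounded nonlinearity, which is the last assertion of the proposition.

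*Step 4: complex extension.* Let $C_0$ bound the derivatives $D\tilde\Phi_j$ on $W_3$, and consider a disc of small radius $r$ about a point of $W_3$. Suppose that $|D\tilde\Phi_j|\le2C_0$ on this disc for all $j<k$.

Then $\tilde\Phi_k$ is defined on the disc, and $|S\tilde\Phi_k|\lesssim C_0^2\sum s_j$ there. Its nonlinearity solves $DN=\frac12N^2+S\tilde\Phi_k$ and is bounded at the center. So it is bounded on the disc, provided $r$ is below a constant independent of $k$ and $n$. Reducing $r$, we get $|D\tilde\Phi_k|\le2C_0$ and $\operatorname{Re}D\tilde\Phi_k\gtrsim1$. This closes the induction and shows that $\tilde\Phi_q$ is univalent on the $r$-neighborhood of $W_3$.

*Step 5: the critical factor.* The map $\varphi_0$ fixes $0$ and $1$, and $N\varphi_0-(p-1)/x=O(\mu^n)$. Hence $\varphi_0-x^p=O(\mu^n)$ in $C^1$ on a definite neighborhood of $[0,1]$.

Take $\Phi=B\circ\tilde\Phi_q$. Part (a) follows from Step 4. Part (b) follows from Steps 3 and 5 and the chain rule for nonlinearities. ∎

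## Appendix B. Maps with integrable nonlinearity

Let $f$ be a $C^1$ circle homeomorphism with $Df>0$ away from $0$. We say that it has *order $p$ and integrable nonlinearity* if $\log Df-(p-1)\log|x|$ extends to an absolutely continuous function on $[-3/4,3/4]$. Its derivative $\nu$ is then in $L^1$. Extend $\nu$ by zero and put
$$\omega(r)=\sup_{|t|\le r}\|\nu(\cdot+t)-\nu\|_{L^1}.$$

**Theorem B.1.** *Let $f$ and $g$ have the same odd order, integrable nonlinearity, and the same rotation number of bounded type. Then their renormalizations converge together in the $C^1$ topology. If $\omega(r)=O(r^\alpha)$ for both maps and some $\alpha>0$, then they are $C^{1+\beta}$ conjugate for some $\beta>0$.*

The last hypothesis allows finitely many singularities of the form $x+x|x|^\alpha$ away from the critical point.

*Proof.* Measure all nonlinearities in $L^1$, including those in the definition of $d$, and replace $C^2$ norms by $W^{2,1}$ norms. Define $e_n$ from the new $\omega$. The justification of the real bounds in §2.2 applies unchanged. There are three places to check.

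*The approximation.* In (14), take $\varepsilon_j=\int_{T_j}|\nu-c_j|$. Let $r\asymp\mu^n$ bound the lengths of the $T_j$, and let $\nu_r$ be the moving average of $\nu$ at scale $r$. Then
$$\|\nu-\nu_r\|_{L^1}\lesssim\omega(r),\qquad \|D\nu_r\|_{L^1}\lesssim\omega(r)/r .$$
Since the $T_j$ have bounded overlap, $\sum\varepsilon_j\lesssim e_n$. The same two bounds give $\int|\nu|\lesssim e_n$ over the domain of the critical factor.

The numbers $s_j$ acquire an extra term $(\ell_jc_j)^2$. These terms have bounded sum, because $\ell_j|c_j|\lesssim\int_{T_j}|\nu|$. Steps 1–5 of Appendix A now apply. They show that each rescaled nonlinearity in Proposition 3.1 is its analytic model plus a function of $L^1$ norm $O(e_n)$. This replaces (3). The proof of Proposition 3.2 is unchanged.

*The Lipschitz estimate.* The height is bounded, so (6) and the bound $|x_a-x_a'|\lesssim\delta$ follow directly from $C^1$ closeness. Lemma 3.3 is not needed. The recursion (9) holds in $L^1$, since $\|(u\circ\phi)D\phi\|_{L^1}\le\|u\|_{L^1}$ for monotone $\phi$. This gives Proposition 3.5, and hence Theorem 3.6.

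*The conjugacy.* In §4, bounded nonlinearity was used only to know that rescaled log-derivatives are Lipschitz. They are now Lipschitz up to an additive error $O(e_n)$. This error is absorbed by $\delta_n$ in (11) and in the estimates of §4.2. ∎

## References

[AK] D. Anosov and A. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, *Trans. Moscow Math. Soc.* 23 (1970), 1–35.

[A] A. Avila, On rigidity of critical circle maps, *Bull. Braz. Math. Soc.* 44 (2013), 611–619.

[CMMT] V. Chandramouli, M. Martens, W. de Melo and C. Tresser, Chaotic period doubling, *Ergod. Th. & Dynam. Sys.* 29 (2009), 381–418.

[D] A. Davie, Period doubling for $C^{2+\epsilon}$ mappings, *Commun. Math. Phys.* 176 (1996), 261–272.

[FM1] E. de Faria and W. de Melo, Rigidity of critical circle mappings I, *J. Eur. Math. Soc.* 1 (1999), 339–392. Numbering follows arXiv:math/9711214.

[FM2] E. de Faria and W. de Melo, Rigidity of critical circle mappings II, *J. Amer. Math. Soc.* 13 (2000), 343–370.

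[GM] P. Guarino and W. de Melo, Rigidity of smooth critical circle maps, *J. Eur. Math. Soc.* 19 (2017), 1729–1783.

[GMM] P. Guarino, M. Martens and W. de Melo, Rigidity of critical circle maps, *Duke Math. J.* 167 (2018), 2125–2188; arXiv:1511.02792.

[H] M. Herman, Conjugaison quasi-symétrique des homéomorphismes du cercle à des rotations, manuscript, 1988.

[KO] Y. Katznelson and D. Ornstein, The differentiability of the conjugation of certain diffeomorphisms of the circle, *Ergod. Th. & Dynam. Sys.* 9 (1989), 643–680.

[KT] K. Khanin and A. Teplinsky, Robust rigidity for circle diffeomorphisms with singularities, *Invent. Math.* 169 (2007), 193–218.

[KY] D. Khmelev and M. Yampolsky, The rigidity problem for analytic critical circle maps, *Mosc. Math. J.* 6 (2006), 317–351.

[LKK] K. de Leeuw, J.-P. Kahane and Y. Katznelson, Sur les coefficients de Fourier des fonctions continues, *C. R. Acad. Sci. Paris* 285 (1977), 1001–1003.

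[MP] W. de Melo and A. Pinto, Rigidity of $C^2$ infinitely renormalizable unimodal maps, *Commun. Math. Phys.* 208 (1999), 91–105.

[MS] W. de Melo and S. van Strien, *One-Dimensional Dynamics*, Springer-Verlag, 1993.

[SK] Ya. Sinai and K. Khanin, Smoothness of conjugacies of diffeomorphisms of the circle with rotations, *Russian Math. Surveys* 44 (1989), 69–99.

[S] G. Świątek, Rational rotation numbers for maps of the circle, *Commun. Math. Phys.* 119 (1988), 109–128.

[Y] M. Yampolsky, Renormalization horseshoe for critical circle maps, *Commun. Math. Phys.* 240 (2003), 75–96.

[Yo] J.-C. Yoccoz, Il n'y a pas de contre-exemple de Denjoy analytique, *C. R. Acad. Sci. Paris* 298 (1984), 141–144.
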